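\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{\tilde b}
\newcommand{\dimh}{\dim_{\mathrm H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{A Dixon theorem for all transitive groups of\\ $p$-adic tree automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
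\maketitle

\begin{abstract}
Let $G$ be any closed, spherically transitive group of $p$-adic automorphisms of the rooted $p$-ary tree. We prove that two random elements of $G$ almost surely generate a subgroup with the same Hausdorff dimension as $G$. This settles a question and a conjecture of Ab\'ert and Vir\'ag for all transitive groups. Transitivity cannot be dropped.

If $G$ has positive dimension, then the conjugacy classes of the two generators may even be prescribed, provided that almost every orbit of each generator on the boundary is infinite. The proof treats the levels of $G$ as linear codes and uses Kneser's theorem for products of codes.
\end{abstract}

\section{Introduction}

Fix a prime $p$. Let $T$ be the infinite rooted $p$-ary tree and let $\Gamma$ be its group of $p$-adic automorphisms, the inverse limit of the iterated wreath products $\Gamma_n=C_p\wr\dots\wr C_p$. For a subgroup $G\subseteq\Gamma$, write $G_n\subseteq\Gamma_n$ for the group induced on level $n$. We call $G$ \emph{spherically transitive} if every $G_n$ is transitive. By \cite{abercrombie,bs}, the Hausdorff dimension of the closure of $G$ is
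\[
\dimh G=\liminf_{n\to\infty}\gamma_n(G),\qquad \gamma_n(G)=\frac{\log|G_n|}{\log|\Gamma_n|}.
\]
Random elements of a closed group are always independent and Haar distributed.

Dixon \cite{dixon} proved that two random permutations of a large set are very likely to generate the alternating or the symmetric group. Ab\'ert and Vir\'ag \cite{av} found a counterpart for trees: three random elements of $\Gamma$ generate a subgroup of dimension $1$. They conjectured that two elements suffice. They also suggested that the phenomenon has nothing to do with wreath products, and asked whether two random elements of an \emph{arbitrary} closed subgroup $G\subseteq\Gamma$ generate a subgroup of dimension $\dimh G$ (Conjecture 7.3 and Question 7.7 in the arXiv version of \cite{av}). We show that this is so whenever $G$ is spherically transitive.

\begin{maintheorem}\label{two}
Let $G\subseteq\Gamma$ be closed and spherically transitive, and let $H$ be generated by two random elements of $G$. Then $\dimh H=\dimh G$ almost surely. If $\dimh G>0$, then almost surely $\log|G_n:H_n|=o(p^n)$.
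\end{maintheorem}

The group $G$ need not be finitely generated, branch or self-similar, and the sequence $\gamma_n(G)$ need not converge. The subgroup $H$ can be very far from transitive. For example, let $G$ consist of the elements that act by the same permutation at all vertices of each even level. Then $\dimh G>0$, while every $2$-generator subgroup has at least $p^{n/2-2}$ orbits on level $n$.

Conjecture 7.6 of \cite{av} says that every closed subgroup of $\Gamma$ has a finitely generated subgroup of the same dimension. For transitive groups we get the following.

\begin{maincorollary}\label{fg}
Every closed, spherically transitive subgroup of $\Gamma$ contains a $2$-generator subgroup of the same dimension.
\end{maincorollary}

Both statements fail already for groups with $p$ orbits on the boundary of $T$; see Example \ref{ex}.

The closest earlier results concern groups with a known branching structure. Siegenthaler \cite{siegenthaler} constructed $2$-generator groups of dimension $1$ on the binary tree. Fari\~na-Asategui, Garaialde Oca\~na and Uria-Albizuri \cite{fgu} constructed $2$-generator subgroups of $\Gamma$ of every dimension, and determined the finitely generated Hausdorff spectra of finitely generated regular branch groups. Freeness of random subgroups of weakly branch and branch groups, and of their boundary actions, is studied in \cite{abert,fr}.

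Theorem \ref{two} follows from a result that uses less randomness. Call $g\in\Gamma$ \emph{aperiodic} if it has $o(p^n)$ cycles on level $n$. Equivalently, almost every ray of $T$ has an infinite orbit under $g$.

\begin{maintheorem}\label{main}
Let $G\subseteq\Gamma$ be closed and spherically transitive, with $\dimh G>0$. Let $a,b\in G$ be aperiodic, let $h\in G$ be random, and let $H=\langle a,b^h\rangle$. Then almost surely $\log|G_n:H_n|=o(p^n)$. In particular, $\dimh H=\dimh G$.
\end{maintheorem}

This is a tree analogue of the theorem of Eberhard and Garzoni \cite{eg} on generating the symmetric group by random permutations of given cycle types. It shows, for instance, that two random conjugates of the adding machine generate a subgroup of $\Gamma$ of dimension $1$. The next result links Theorems \ref{two} and \ref{main}.

\begin{maintheorem}\label{aperiodic}
Let $G\subseteq\Gamma$ be closed and spherically transitive, with $\dimh G>0$. Then a random element of $G$ is almost surely aperiodic.
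\end{maintheorem}

Together, Theorems \ref{main} and \ref{aperiodic} give a version of the $3/2$-generation of finite simple groups \cite{gk}.

\begin{maincorollary}\label{threehalves}
Let $G$ be as in Theorem \ref{main} and let $a\in G$ be aperiodic. Then $\dimh\langle a,b\rangle=\dimh G$ for almost every $b\in G$.
\end{maincorollary}

The proof in \cite{av} produces elements supported on small subtrees, and a general $G$ need not supply these. We work instead with the \emph{layers} of $H$: the kernel of $H_{n+1}\to H_n$ is a linear code of length $p^n$. Using Kaloujnine's polynomial description of $\Gamma$ \cite{kal}, we cut a layer into shorter codes. Commutation with an earlier layer multiplies these codes coordinatewise by that layer. A variance argument, of the kind used for polar codes \cite{arikan}, finds a level where this multiplication hardly increases their dimensions. Kneser's theorem for codes, due to Mirandola and Z\'emor \cite{mz}, then shows that they are essentially defined by conditions on boundedly many coordinates.

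The second tool is a count of cocycles, which shows that random generators are unlikely to satisfy such conditions. As in \cite[Section 3]{av}, the randomness comes from the many free generators of a vertex stabilizer. To use it we must know that the stabilizers in the finite quotients of $H$ need far fewer generators than Schreier's formula allows. We prove this, and the largeness of the layers, by a simultaneous induction.

The paper is organized as follows. Section \ref{layers} introduces layers and proves Theorem \ref{aperiodic}. Sections \ref{codes} and \ref{stabs} contain two deterministic lemmas, on products of codes and on vertex stabilizers. Section \ref{step} analyzes a single random level. The induction is carried out in Section \ref{dimension}, which proves Theorems \ref{two} and \ref{main}. Section \ref{limits} discusses the hypotheses.

\section{Layers}\label{layers}

In this section we fix notation and show that random elements are aperiodic.

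Let $\FF=\FF_p$. The vertices of $T$ are the finite words over $\FF$, and $X_n=\FF^n$ is level $n$. An element $g\in\Gamma$ is given by its {\bf labels} $g(x)\in\FF$, through the rule
\[
(xz)^g=x^g\,(z+g(x))\qquad(x\in X_n,\ z\in\FF).
\]
Let $\lambda_n(g)\in\FF^{X_n}$ be the vector of labels on level $n$. With the action $(g\cdot f)(x)=f(x^g)$ on functions, $\lambda_n$ is a cocycle:
\begin{equation}\label{cocycle}
\lambda_n(gg')=\lambda_n(g)+g\cdot\lambda_n(g').
\end{equation}
For a subspace $V\subseteq\FF^X$ and $Y\subseteq X$, we write $V|_Y$ for the space of restrictions to $Y$.

The {\bf $n$th layer} of a subgroup $G\subseteq\Gamma$ is
\[
V_n(G)=\{\lambda_n(g): g\in G\text{ acts trivially on }X_n\}.
\]
It is a $G$-invariant subspace of $\FF^{X_n}$, and
\begin{equation}\label{order}
\log_p|G_n|=\sum_{\ell<n}\dim V_\ell(G).
\end{equation}

Until the last section, $G$ is closed and spherically transitive, $\dimh G>0$, and $V_n=V_n(G)$. Choose $\delta>0$ and $m_0$ so that $\gamma_n(G)>2\delta$ for all $n\ge m_0$, and choose an integer $q$ with $p^{-q}\le\delta$. Call a level $\ell$ {\bf dense} if $\dim V_\ell\ge\delta p^\ell$.

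\begin{lemma}\label{dense}
Among any $q$ consecutive levels $\ell\ge m_0$ there is a dense one. If $\ell$ is dense, then $\dim V_\ell|_Y\ge\delta|Y|$ for every $Y\subseteq X_\ell$.
\end{lemma}

\begin{proof}
If none of $n-q,\dots,n-1$ is dense, then \eqref{order} gives $\gamma_n(G)\le\delta+p^{-q}\le2\delta$. This proves the first claim.

For the second, choose $Z\subseteq X_\ell$ with $|Z|=\dim V_\ell$ and $V_\ell|_Z=\FF^Z$. Every translate $Z^g$, $g\in G$, has the same property, so $\dim V_\ell|_Y\ge|Z^g\cap Y|$. By transitivity the average of the right hand side over $g$ is $|Z||Y|p^{-\ell}$.
\end{proof}

The following proof ends with the standard bound on the rate of a code with many disjoint recovery sets, as in \cite{kt}.

\begin{proof}[Proof of Theorem \ref{aperiodic}]
Let $g\in G$ be random. By Fubini's theorem it suffices to show that a fixed ray $\xi=(\xi_0,\xi_1,\dots)$ almost surely has an infinite orbit under $g$. Suppose not. Then the distribution of $\xi^{g^s}$ has an atom for some $s\ge1$. Take the least such $s$, let $\xi'$ be an atom, and let $E$ be the event $\xi^{g^s}=\xi'$.

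Given the action of $g$ on $X_\ell$, the vector $\lambda_\ell(g)$ is uniform on a coset of $V_\ell$. The element $g^s$ adds $\sum_{i<s}g(\xi_\ell^{g^i})$ to the last letter of $\xi_{\ell+1}$. Hence the conditional probability of $E$ is at most $1/p$, unless
\begin{equation}\label{check}
v(\xi_\ell)=-\sum_{0<i<s}v(\xi_\ell^{g^i})\qquad\text{for all }v\in V_\ell.
\end{equation}
By L\'evy's zero-one law, this conditional probability tends to $1$ for almost every $g\in E$. So for almost every $g\in E$, equation \eqref{check} holds for all large $\ell$.

Take $t$ independent samples $g_1,\dots,g_t$ from $E$. By the minimality of $s$, the $t$ sets $\{\xi^{g_k^i}:0<i<s\}$ are almost surely pairwise disjoint. Now use \eqref{check} and transitivity. For all large $\ell$, each $x\in X_\ell$ has $t$ disjoint sets of fewer than $s$ vertices, such that the restriction of $v\in V_\ell$ to any one of them determines $v(x)$.

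Let $Z$ contain each vertex of $X_\ell$ independently with probability $\delta/2$. Let $Z'$ be the set of vertices none of whose $t$ sets lies in $Z$. Every $v\in V_\ell$ is determined by its values on $Z\cup Z'$. Taking expectations,
\[
\dim V_\ell\le\left(\delta/2+\big(1-(\delta/2)^{s-1}\big)^t\right)p^\ell .
\]
If $t$ is large, this says that no large level is dense, contradicting Lemma \ref{dense}.
\end{proof}

\section{Products of codes}\label{codes}

The aim of this section is to show that a code which hardly grows under multiplication by a large code is almost defined by local conditions.

Let $Y$ be a finite set. For subspaces $B,U\subseteq\FF^Y$, let $B*U$ be the span of the coordinatewise products $bu$ with $b\in B$, $u\in U$. A nonzero subspace is {\bf indecomposable} if it is not the direct sum of two nonzero subspaces with disjoint supports. Every subspace is, in a unique way, a direct sum of indecomposable components with disjoint supports. We use the following case of Kneser's theorem for codes.

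\begin{theorem}[Mirandola and Z\'emor {\cite[Theorem 3.3]{mz}}]\label{kneser}
Suppose that $B,U\subseteq\FF^Y$ both have support $Y$ and that $B*U$ is indecomposable. Then $\dim B*U\ge\dim B+\dim U-1$.
\end{theorem}

Say that $x,y\in\supp B$ are {\bf tied} in $B$ if $\dim B|_{\{x,y\}}=1$. This is an equivalence relation on $\supp B$. For a family $\CC$ of disjoint nonempty subsets of $Y$, define the {\bf hull} of $U$ by
\[
U^\CC=\{f\in\FF^Y: f|_\kappa\in U|_\kappa\text{ for all }\kappa\in\CC\}.
\]

\begin{lemma}\label{hull}
Let a group act on $Y$, and let $B,U\subseteq\FF^Y$ be invariant subspaces. Let $0<\alpha\le1$ and $e\ge0$, and assume that $\dim B|_Z\ge\alpha(|Z|-e)$ for every invariant $Z\subseteq Y$. Let $\CC$ be the family of tie classes of $B$ of size at most $2/\alpha$. Then
\[
\dim U^\CC\le\dim B*U+\frac2\alpha\,(\dim B*U-\dim U)+\frac{5e}\alpha.
\]
\end{lemma}

\begin{proof}
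The set $Y\setminus\supp B$ is invariant, so it has at most $e$ points. Let $Y'$ be the set of points not covered by $\CC$. It is invariant and $\dim B|_{Y'}\le\alpha|Y'|/2$, so $|Y'|\le2e$.

Let $\pi$ run over the supports of the indecomposable components of $B*U$. These sets partition $\supp B\cap\supp U$. Applying Theorem \ref{kneser} on each of them gives
\begin{equation}\label{parts}
\dim B*U\ge\sum_\pi\dim U|_\pi+\sum_\pi(\dim B|_\pi-1).
\end{equation}
The first sum is at least $\dim U-e$. Let $Z$ be the union of the sets $\pi$ with $\dim B|_\pi\ge2$. It is invariant, so
\[
\alpha(|Z|-e)\le\dim B|_Z\le2\sum_\pi(\dim B|_\pi-1)\le2(\dim B*U-\dim U+e).
\]
Each of the other sets $\pi$ lies in a single tie class. Therefore
\[
\dim U^\CC=|Y'|+\sum_{\kappa\in\CC}\dim U|_\kappa\le2e+|Z|+\sum_\pi\dim U|_\pi .
\]
The last sum is at most $\dim B*U$ by \eqref{parts}, and the lemma follows.
\end{proof}

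\section{Ranks of vertex stabilizers}\label{stabs}

In this section we show how a large layer limits the number of generators of vertex stabilizers in finite quotients.

Let the free group $F$ of rank $2$ act on $T$ through a homomorphism to $\Gamma$, and write $F_x$ for the stabilizer of a vertex $x$. We say that $x$ {\bf branches} if $F_x$ is transitive on the children of $x$. In that case all the children have the same stabilizer, which is normal of index $p$ in $F_x$. Otherwise $F_x$ fixes every child.

Fix a vertex $c$ on level $m$, and put
\[
\Phi=F_c,\qquad L=|F:\Phi|.
\]
From now on \emph{invariant} means $\Phi$-invariant. For $\ell\ge m$, let $X_\ell(c)$ be the set of descendants of $c$ on level $\ell$. If $J\subseteq X_n$ and $\ell\le n$, let $J_\ell$ be the set of ancestors of $J$ on level $\ell$. For an invariant set $Y\subseteq X_\ell$ define
\[
K(Y)=\{w\in\Phi: w\text{ fixes }Y\text{ pointwise}\},\qquad B(Y)=\lambda_\ell(K(Y))|_Y .
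\]
The subgroup $K(Y)$ is normal of $p$-power index in $\Phi$. By \eqref{cocycle}, the map $K(Y)\to\FF^Y$ given by the labels is a $\Phi$-equivariant homomorphism, so $B(Y)$ is an invariant subspace.

For a finite $p$-group $Q$, let $d(Q)=\dim\Hom(Q,\FF)$ be its minimal number of generators. Suppose that $R$ is normal of $p$-power index in $\Phi$ and fixes $x\in X_\ell(c)$. We set
\[
r(x,R)=\frac{d(F_x/R)}{|F:F_x|}.
\]
This quantity is constant on $\Phi$-orbits, and it does not increase when $R$ is enlarged. Schreier's formula gives
\begin{equation}\label{schreier}
r(x,R)\le2,\qquad r(y,R)\le r(x,R)\quad\text{if $y$ is a child of $x$ fixed by }R.
\end{equation}
The next lemma improves the second inequality.

\begin{lemma}\label{rank}
Let $Y\subseteq X_\ell(c)$ be an invariant set of branching vertices, let $Y^+$ be the set of their children, and let $K=K(Y^+)$. Let $R\subseteq K$ be normal of $p$-power index in $\Phi$. Then there is an invariant function $f\ge0$ on $Y$ with the following properties.
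\begin{enumerate}
\item[(i)] For every $x\in Y$ and every child $y$ of $x$,
\[
r(y,R)\le\Big(1-\frac1p\Big)r(x,R)+\frac1p\,r(x,K)+\frac{f(x)}{|F:F_y|}.
\]
\item[(ii)] If $Z\subseteq Y$ and $B(Y)|_Z=\FF^Z$, then $\sum_{x\in Z}f(x)\le\log_p|K:R|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q'$ has index $p$ in a finite $p$-group $Q$, then the $Q$-invariant elements of $\Hom(Q',\FF)$ form a space of dimension at most $d(Q)$. This follows from the inflation-restriction sequence, as $H^1(C_p,\FF)$ and $H^2(C_p,\FF)$ are both one-dimensional.

Let $\mathcal X=\Hom(F_y/R,\FF)$. A generator $\sigma$ of $F_x/F_y$ acts on $\mathcal X$ by conjugation. The operator
\[
N=(\sigma-1)^{p-1}=1+\sigma+\dots+\sigma^{p-1}
\]
does not depend on the choice of $\sigma$. Define $f(x)$ to be the dimension of the space of restrictions to $K$ of the elements of $N\mathcal X$.

We have $\dim\ker N\le(p-1)\dim\ker(\sigma-1)\le(p-1)\,d(F_x/R)$. An element of $N\mathcal X$ that vanishes on $K$ is a $\sigma$-invariant character of $F_y/K$. Hence $\dim N\mathcal X\le d(F_x/K)+f(x)$. Adding these two bounds and dividing by $|F:F_y|=p|F:F_x|$ gives (i).

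For (ii), choose for each $x\in Z$ characters $\chi_{x,1},\dots,\chi_{x,f(x)}$ in the space $\mathcal X$ belonging to $x$, so that the $N\chi_{x,i}$ are linearly independent on $K$. All the $\chi_{x,i}$ together define a homomorphism
\[
\Psi:K/R\to\bigoplus_{x\in Z}\FF^{f(x)}.
\]
We show that $\Psi$ is onto. Given $x\in Z$, choose $u\in K(Y)$ with label $1$ at $x$ and label $0$ at the other points of $Z$. For $w\in K$ put $w'=[w,u,\dots,u]\in K$, with $p-1$ copies of $u$. Then $\chi_{x,i}(w')=(N\chi_{x,i})(w)$. For $x'\ne x$ in $Z$, the element $u$ fixes the children of $x'$, so $\chi_{x',i}(w')=0$. Thus the image of $\Psi$ contains the summand belonging to $x$.
\end{proof}

\section{One random level}\label{step}

In this section we give conditions on the earlier levels under which the next layer of $H$ is large.

Let $a,b,h$ be as in Theorem \ref{main} and write $\tb=b^h$. The free group $F$ acts on $T$ through $a$ and $\tb$, and we give its two generators the same names. Fix a level $n$. Throughout the section we condition on the {\bf past}, by which we mean the action of $h$ on $X_n$. The past determines the action of $F$ on $X_n$.

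Given the past, $h=h_0v$ with $h_0$ fixed and $v$ random in the stabilizer of level $n$ in $G$. By \eqref{cocycle},
\[
\lambda_n(\tb)=\lambda_n(b^{h_0})+(\tb-1)\cdot\lambda_n(v).
\]
So $\lambda_n(\tb)$ is uniform on a coset of $(\tb-1)V_n$.

\begin{definition}
A {\bf frame} consists of a vertex $c$ on a level $m\le n$ and nonempty invariant sets $J\subseteq I\subseteq X_n$ with $J\subseteq X_n(c)$. We write $\bar J$ for the union of the $F$-translates of $J$, so that $|\bar J|=L|J|$, and we put
\[
U=B(I)|_J,\qquad V=V_n|_{\bar J}.
\]
A normal subgroup $R$ of $\Phi$ is {\bf admissible} if $R\subseteq K(I)$ and $|K(I):R|$ divides $p^{|J|}$. For $m\le\ell\le n$, the frame is {\bf $\theta$-tame at level $\ell$} if
\begin{enumerate}
\item[(T1)] each of $a$ and $\tb$ has at most $\theta L|J|$ cycles on $\bar J$, and
\item[(T2)] $\sum_{x\in J_\ell}r(x,R)\le\theta|J|$ for every admissible $R$.
\end{enumerate}
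\end{definition}

Of these objects, only $U$ is not determined by the past. Our goal is to show that $\dim U$ is not much less than $\dim V/L$. We compare the two spaces one subquotient at a time.

A {\bf piece} $P$ over an invariant set $Y\subseteq J_\ell$ is a pair $E'\subseteq E$ of $\Phi$-submodules of $\FF^J$, together with an isomorphism $E/E'\cong\FF^Y$. Coinduction from $\Phi$ to $F$ turns $E$ into the $F$-module
\[
\bar E=\{f\in\FF^{\bar J}:(w\cdot f)|_J\in E\text{ for all }w\in F\}.
\]
We have $\bar E/\bar E'\cong\FF^{\bar Y}$, where $\bar Y$ is the union of the $F$-translates of $Y$. Let $U_P\subseteq\FF^Y$ be the image of $U\cap E$, and let $V_P\subseteq\FF^{\bar Y}$ be the image of $V\cap\bar E$.

\begin{lemma}[Local conditions are unlikely]\label{local}
Let $C\ge1$ be an integer, let $\eta>0$, and let $\theta\le\eta/(10C^2)$. Fix a frame that is $\theta$-tame at level $\ell$, a piece $P$ over $Y\subseteq J_\ell$, and an invariant family $\CC$ of disjoint nonempty subsets of $Y$ of size at most $C$. Then
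\[
\dim U_P^\CC\ge\frac{\dim V_P}L-\eta|J|
\]
with probability at least $1-p^{-\eta L|J|/2}$.
\end{lemma}

\begin{proof}
Write $k=L|J|$, and let $\lambda:F\to\FF^{\bar J}$ be the restriction of $\lambda_n$ to $\bar J$. This cocycle determines $U$. The vector $\lambda(a)$ is fixed, and $\lambda(\tb)$ is uniform on a coset of $(\tb-1)V$. The codimension of $(\tb-1)V$ in $V$ equals the dimension of the fixed space of $\tb$ in $V$, which is at most $\theta k$ by (T1). So, at the cost of multiplying probabilities by $p^{\theta k}$, we may assume that $\lambda(\tb)$ is uniform on a coset of $V$.

Condition also on $\lambda(\tb)$ modulo $V\cap\bar E$. Any two of the remaining possibilities for $\lambda$ differ by a cocycle with values in $V\cap\bar E$. Hence the subgroup
\[
R=\{w\in K(I):\lambda(w)|_J\in E\}
\]
is now determined. It is admissible, and $U_P$ is the image of $\lambda(R)|_J$ in $\FF^Y$.

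If the conclusion fails, then $U_P$ lies in an invariant subspace $W\subseteq\FF^Y$ such that
\begin{equation}\label{W}
W=W^\CC,\qquad L\dim W<\dim V_P-\eta k.
\end{equation}
By (T1), $a$ has at most $\theta k$ cycles on $\bar Y$. So $\Phi$ has at most $\theta k$ orbits on $Y$, and therefore on $\CC$. Since $W$ is determined by the spaces $W|_\kappa$ for one $\kappa$ from each orbit, there are at most $p^{C^2\theta k}$ such $W$. Fix one of them.

Let $A=\FF^Y/W$, let $\bar A$ be the coinduced $F$-module, and let $\pi:\bar A\to A$ be the natural projection. Let $M$ be the image of $V_P$ in $\bar A$. By \eqref{W}, $\dim M>\eta k$. Let $\mathcal Z$ be the space of cocycles $z:F\to M$ with $z(a)=0$ and $\pi z(R)=0$. If two possibilities for $\lambda$ both give $U_P\subseteq W$, then their difference maps into $\mathcal Z$. As $F$ is free, the cocycles $F\to M$ vanishing at $a$ correspond bijectively to the elements of $M$. Thus
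\begin{equation}\label{prob}
\mathbf P(U_P\subseteq W)\le|\mathcal Z|/|M|.
\end{equation}

By Shapiro's lemma \cite[III.6]{brown}, the map $z\mapsto\pi z|_\Phi$ induces an isomorphism $H^1(F,\bar A)\to H^1(\Phi,A)$. The group $R$ acts trivially on $A$, and for $z\in\mathcal Z$ the cocycle $\pi z|_\Phi$ factors through $\Phi/R$. If its class is zero, then $z$ is the coboundary of a vector of $\bar A$ fixed by $a$. These vectors form a space of dimension $\dim\bar A/(a-1)\bar A$, which is at most $\theta k$ because $\bar A$ is a quotient of $\FF^{\bar Y}$. Therefore
\[
\dim\mathcal Z\le\theta k+\dim H^1(\Phi/R,A).
\]

Now $A=\bigoplus_{\kappa\in\CC}\FF^\kappa/W|_\kappa$. Choose one $\kappa$ from each orbit on $\CC$, and a point $y\in\kappa$. The chosen points lie in different orbits. The stabilizer $\Phi_\kappa$ of the set $\kappa$ contains $F_y$ with index at most $C$. By Shapiro's lemma again, the orbit of $\kappa$ contributes
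\[
\dim H^1(\Phi_\kappa/R,\;\FF^\kappa/W|_\kappa)\le C\,d(\Phi_\kappa/R)\le C\,d(F_y/R)+C^2
\]
to $\dim H^1(\Phi/R,A)$. Moreover $d(F_y/R)=L\sum_{x\in y^\Phi}r(x,R)$. By (T2) we get $\dim H^1(\Phi/R,A)\le C\theta k+C^2\theta k$.

Summing \eqref{prob} over $W$ and restoring the factor $p^{\theta k}$, we see that the conclusion fails with probability at most $p^{5C^2\theta k-\eta k}\le p^{-\eta k/2}$.
\end{proof}

We now combine this with Lemma \ref{hull} to pass from hulls to the codes themselves.

\begin{proposition}[The next layer is large]\label{next}
For all $\alpha,\eta\in(0,1]$ there are an integer $j\ge1$ and constants $\theta,\tau,C_0>0$, depending only on $\alpha,\eta,p,q$, with the following property. Fix a frame with $m_0\le m\le n-j$. Suppose that for every dense level $\ell$ with $n-j\le\ell<n$,
\begin{enumerate}
\item[(a)] the frame is $\theta$-tame at level $\ell$;
\item[(b)] every vertex of $J_\ell$ branches;
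\item[(c)] $\dim B(J_\ell)|_Z\ge\alpha|Z|$ for every invariant $Z\subseteq J_\ell$ with $|Z|\ge\theta|J|$.
\end{enumerate}
Then $\dim U\ge\dim V/L-\eta|J|$ with probability at least $1-C_0p^{-\tau L|J|}$.
\end{proposition}

\begin{proof}
\emph{Cutting into pieces.} For $\ell=n,n-1,\dots,n-j$ we construct a filtration of $\FF^J$ whose successive quotients form a set $\PP_\ell$ of pieces over nonempty subsets of $J_\ell$. The set $\PP_n$ consists of the single piece $\FF^J$.

Let $P\in\PP_{\ell+1}$ lie over $Y$, and let $Y'$ be the set of branching parents of vertices of $Y$. All children of $Y'$ belong to $Y$. A function on these children can be written uniquely as
\[
f(xz)=\sum_{i<p}f_i(x)z^i\qquad(x\in Y',\ z\in\FF).
\]
The functions of degree at most $i$ in $z$ form a submodule. Taking the coefficient of $z^i$ identifies the successive quotients with $\FF^{Y'}$. This gives $p$ pieces $P_0,\dots,P_{p-1}$ over $Y'$. The rest of $Y$ is a disjoint union of at most $p$ invariant sets, each of which maps injectively to level $\ell$. Each of these gives one more piece. So $P$ splits into at most $2p$ pieces, and $|\PP_\ell|\le(2p)^j$.

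If $\ell$ is dense, then by (b) only $P_0,\dots,P_{p-1}$ occur. For $w\in K(J_\ell)$ and $f=f_0+f_1z$ we have $w\cdot f-f=\lambda_\ell(w)f_1$. Since $U_P$ is invariant, it follows that
\begin{equation}\label{mult}
B(J_\ell)|_{Y'}*U_{P_1}\subseteq U_{P_0}.
\end{equation}

\emph{Choosing a level.} For a piece $P$ over $Y$, put
\[
|P|=|Y|,\qquad u_P=\frac{\dim U_P}{|P|},\qquad v_P=\frac{\dim V_P}{L|P|}.
\]
The quantities $|P|$, $\dim U_P$ and $\dim V_P$ are additive when a piece is split. Hence the sums
\[
\mathcal E_\ell=\sum_{P\in\PP_\ell}|P|(u_P^2+v_P^2)\in[0,2|J|]
\]
satisfy
\[
\mathcal E_\ell-\mathcal E_{\ell+1}=\sum_{P\in\PP_{\ell+1}}\sum_Q|Q|\big((u_Q-u_P)^2+(v_Q-v_P)^2\big),
\]
where $Q$ runs over the pieces into which $P$ splits. By Lemma \ref{dense} there are at least $k=\lfloor j/q\rfloor$ dense levels in $[n-j,n)$. For one of them, say $\ell$, we have $\mathcal E_\ell-\mathcal E_{\ell+1}\le2|J|/k$. For $P\in\PP_{\ell+1}$ put
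\[
\Delta_P=|u_{P_0}-u_P|+|u_{P_1}-u_P|+|v_{P_1}-v_P|.
\]
Since $|P_i|=|P|/p$ and $\sum_P|P|=|J|$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\sum_{P\in\PP_{\ell+1}}|P|\Delta_P\le\sqrt{6p/k}\;|J|.
\end{equation}

\emph{Comparing $U$ and $V$.} For $P\in\PP_{\ell+1}$, let $\CC$ be the family of tie classes of $B(J_\ell)|_{Y'}$ of size at most $2/\alpha$. By (c), Lemma \ref{hull} applies with $e=\theta|J|$. Together with \eqref{mult} it gives
\[
\dim U_{P_1}^\CC\le\frac{|P|}p\Big(u_P+\frac{3\Delta_P}\alpha\Big)+\frac{5\theta|J|}\alpha .
\]
Put $\eta'=\eta/(4p(2p)^j)$ and $C=\lceil2/\alpha\rceil$, and assume that $\theta\le\eta'/(10C^2)$. The pieces and the families $\CC$ are determined by the past. We may therefore apply Lemma \ref{local} to the pieces $P_1$ on all dense levels in $[n-j,n)$ at once. Outside an event of probability at most $j(2p)^jp^{-\eta'L|J|/2}$, it gives
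\[
\dim U_{P_1}^\CC\ge\frac{|P|}p(v_P-\Delta_P)-\eta'|J|
\]
for all $P\in\PP_{\ell+1}$. Combining the two bounds, summing over $P$ and using \eqref{cs}, we get
\[
\frac{\dim V}L-\dim U=\sum_P|P|(v_P-u_P)
\le\left(\frac4\alpha\sqrt{\frac{6p}k}+\frac{5p(2p)^j\theta}\alpha+\frac\eta4\right)|J|.
\]
Choose first $j$ large and then $\theta$ small, so that the right hand side is at most $\eta|J|$.
\end{proof}

\section{The dimension of the random subgroup}\label{dimension}

We now prove Theorem \ref{main}. A group with two generators cannot have large layers near the root. We therefore start the induction below a vertex with a long orbit, whose stabilizer has many generators, and return to the whole tree at the end.

Put $\beta=1/(4q)$. Let $c$ be a vertex on a level $m\ge m_0$, and keep the notation of Section \ref{stabs}. For $t\ge0$ and $n=m+t$, consider the following property.

\begin{quote}
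$(\mathrm B_t)$\quad If $n$ is dense, then $\dim B(I)|_J\ge\delta|J|/2$ for all nonempty invariant sets $J\subseteq I$ such that $J\subseteq X_n(c)$, $|I|\le p^{\beta t}|J|$, and either $I\subseteq X_n(c)$ or $I=X_n$.
\end{quote}

We call $c$ {\bf good} if $(\mathrm B_t)$ holds for all $t\ge0$. The set of good vertices is $F$-invariant.

Suppose that $(\mathrm B_u)$ holds for all $u<t$. Taking $I=J$ to be a single orbit, we see that every descendant of $c$ on a dense level $\ell<m+t$ branches. By Lemma \ref{dense},
\begin{equation}\label{orbits}
|y^\Phi|\ge p^{\lfloor u/q\rfloor}\ge p^{4\beta u-1}\qquad(y\in X_{m+u}(c),\ u\le t).
\end{equation}
We also note that if $I\subseteq X_{m+t}(c)$ is invariant, or $I=X_{m+t}$, then
\begin{equation}\label{index}
\log_p|\Phi:K(I)|\le(t+1)|I|.
\end{equation}
Indeed, in the first case each of the $t$ levels of ancestors contributes at most $|I|$, and in the second case $|\Gamma_{m+t}|\le p^{|I|}$.

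The first half of the induction is deterministic.

\begin{lemma}[Large layers give small ranks]\label{small}
For every $\theta>0$ there is $L_0=L_0(\theta)$ with the following property. Suppose that $L\ge L_0$ and that $(\mathrm B_u)$ holds for all $u<t$. Let $R$ be normal of index $p^s$ in $\Phi$, and let $Y\subseteq X_{m+t}(c)$ be fixed pointwise by $R$. Then
\[
\sum_{y\in Y}r(y,R)\le\theta|Y|+2sp^{-2\beta t}.
\]
\end{lemma}

\begin{proof}
Write $j=\lfloor\sqrt t\rfloor$ and
\[
\eps_t=2(1-1/p)^{\lfloor j/q\rfloor}+j\,p^{3\beta t-4\beta(t-j)+1}.
\]
This sequence is summable. Choose $t_0\ge1$ so that $\sum_{t>t_0}\eps_t\le\theta/2$ and
\begin{equation}\label{t0}
p^j(2j/\delta+t)\,p^{-\beta(t-j)}<1\qquad\text{for all }t>t_0.
\end{equation}
Put $\theta_t=\theta/2+\sum_{t_0<u\le t}\eps_u\le\theta$. Since $r\le2$, it suffices to prove the following statement by induction on $t$.

\begin{quote}
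$(\mathrm A_t)$\quad If $R$ is normal of index $p^s$ in $\Phi$, then at most $sp^{-2\beta t}$ vertices $y\in X_{m+t}(c)$ are fixed by $R$ and satisfy $r(y,R)>\theta_t$.
\end{quote}

We always have $r(y,R)\le s/L$. So if any such vertex exists, then $s>\theta L/2$. For $t\le t_0$ and $L$ large, this gives $sp^{-2\beta t}\ge p^t$, and $(\mathrm A_t)$ holds.

Let $t>t_0$ and $n=m+t$. Let $J$ be the set of vertices counted in $(\mathrm A_t)$. It is invariant and $R\subseteq K(J)$. Suppose for a contradiction that $s<p^{2\beta t}|J|$.

For each dense $\ell\in[n-j,n)$, all vertices of $J_\ell$ branch, and $J_{\ell+1}$ is the set of their children. Apply Lemma \ref{rank} to $J_\ell$, and let $E_\ell$ be the invariant set of $x\in J_\ell$ with $f(x)>p^{3\beta t}$. We claim that
\[
|E_\ell|\le(2/\delta)\,p^{-\beta(t-j)}|J|.
\]
This is clear if $p^{\beta(\ell-m)}|E_\ell|<|J_\ell|$. Otherwise $(\mathrm B_{\ell-m})$ gives a set $Z\subseteq E_\ell$ with $|Z|\ge\delta|E_\ell|/2$ and $B(J_\ell)|_Z=\FF^Z$. Then Lemma \ref{rank}(ii) yields $p^{3\beta t}\delta|E_\ell|/2\le s<p^{2\beta t}|J|$, and the claim follows.

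Let $E$ be the set of $x\in J_{n-j}$ with $r(x,K(J))>\theta_{t-j}$. Counting as in \eqref{index}, we have $\log_p|\Phi:K(J)|\le t|J|$. So $(\mathrm A_{t-j})$ gives $|E|\le t\,p^{-2\beta(t-j)}|J|$. Each vertex of these exceptional sets has at most $p^j$ descendants in $J$. By \eqref{t0}, some $y\in J$ has no ancestor in $E$ or in any $E_\ell$.

Let $y_\ell$ be the ancestor of $y$ on level $\ell$. For $n-j\le\ell<n$, \eqref{schreier} gives
\[
r(y_\ell,K(J_{\ell+1}))\le r(y_\ell,K(J))\le r(y_{n-j},K(J))\le\theta_{t-j}.
\]
Put $\rho_\ell=\max\{0,\,r(y_\ell,R)-\theta_{t-j}\}$. By \eqref{schreier}, this sequence is non-increasing and $\rho_{n-j}\le2$. At each of the at least $\lfloor j/q\rfloor$ dense levels $\ell$, Lemma \ref{rank}(i) and \eqref{orbits} give
\[
\rho_{\ell+1}\le(1-1/p)\rho_\ell+p^{3\beta t-4\beta(t-j)+1}.
\]
Therefore $\rho_n\le\eps_t$, and $r(y,R)\le\theta_{t-j}+\eps_t\le\theta_t$. This contradicts $y\in J$.
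\end{proof}

The second half of the induction uses the randomness.

\begin{lemma}[Small ranks give large layers]\label{good}
For every $\eps>0$ there is $\theta>0$ with the following property. Let $c$ be a vertex on a level $m\ge m_0$, and condition on the action of $h$ on $X_m$. If each of $a$ and $\tb$ has at most $\theta L$ cycles on the $F$-orbit of $c$, then $c$ is good with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{next} with $\alpha=\eta=\delta/2$, and call the resulting constants $j,\theta_0,\tau,C_0$. We may assume that $\tau\le\delta/4$ and $C_0\ge1$. Put $s_t=(t+1)p^{\beta t}+1$, and choose $t_1\ge j$ so that
\begin{equation}\label{t1}
p^{-\beta(t-j)}\le\theta_0,\qquad 2s_t\,p^{-2\beta(t-j)}\le\theta_0/2\qquad\text{for all }t>t_1.
\end{equation}
We will take $\theta$ small in terms of these constants and $\eps$. This makes $L\ge1/\theta$ large.

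Let $n=m+t$ be dense. Condition on the action of $h$ on $X_n$. This determines whether $(\mathrm B_u)$ holds for all $u<t$; assume that it does. Let $J\subseteq I$ be as in $(\mathrm B_t)$, and consider the frame $(c,J,I)$. We claim that
\begin{equation}\label{pair}
\mathbf P\big(\dim B(I)|_J<\delta|J|/2\big)\le C_0p^{-\tau L|J|}.
\end{equation}
By Lemma \ref{dense} we have $\dim V\ge\delta L|J|$, so the event in \eqref{pair} implies that $\dim U<\dim V/L-\delta|J|/2$.

Each vertex in the orbit of $c$ has exactly $|J|$ descendants in $\bar J$. So each of $a$ and $\tb$ has at most $\theta L|J|$ cycles on $\bar J$, which gives (T1). By \eqref{index}, every admissible $R$ satisfies $\log_p|\Phi:R|\le s_t|J|$.

Suppose first that $t\le t_1$. Then $r(y,R)\le s_{t_1}p^{t_1}/L$ for all $y\in J$. So, for small $\theta$, the frame is tame enough at level $n$ to apply Lemma \ref{local} to the piece $\FF^J$, with $\CC=\{J\}$, $C=p^{t_1}$ and $\eta=\delta/2$. Here $U^\CC=U$, and \eqref{pair} follows.

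Now suppose that $t>t_1$, and let $\ell\in[n-j,n)$ be dense. If $L\ge L_0(\theta_0/2)$, then Lemma \ref{small} and \eqref{t1} show that (T2) holds at level $\ell$ with the constant $\theta_0$. We have already seen that the vertices of $J_\ell$ branch. If $Z\subseteq J_\ell$ is invariant and $|Z|\ge\theta_0|J|$, then $|J_\ell|\le p^{\beta(\ell-m)}|Z|$ by \eqref{t1}. So $(\mathrm B_{\ell-m})$ gives $\dim B(J_\ell)|_Z\ge\delta|Z|/2$. Proposition \ref{next} now gives \eqref{pair}.

It remains to sum over the pairs $(J,I)$ with $|J|=k$. By \eqref{orbits} we have $k\ge p^{4\beta t-1}$. Apart from the choice $I=X_n$, each of $I$ and $J$ is a union of at most $p^{1-3\beta t}k$ of the at most $p^t$ orbits on $X_n(c)$. Since $(t+1)p^{-3\beta t}$ is bounded, the number of pairs is at most $p^{C_1k}$, where $C_1$ depends only on $p$ and $q$. Considering the first $t$ for which $(\mathrm B_t)$ fails, we find that $c$ fails to be good with probability at most
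\[
\sum_{t\ge0}\ \sum_{k\ge p^{4\beta t-1}}C_0\,p^{(C_1-\tau L)k}.
\]
This tends to $0$ as $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The elements $a$ and $\tb$ have $o(p^m)$ cycles on $X_m$, and these numbers do not depend on $h$. So, for each fixed $\theta$, the orbits that violate the hypothesis of Lemma \ref{good} contain only $o(p^m)$ vertices of $X_m$. Hence the proportion of good vertices in $X_m$ tends to $1$ in probability. It follows that almost surely:

\begin{quote}
(I)\quad For all $\eps>0$ and $L_1$, there is a level $m\ge m_0$ on which at least a $1-\eps$ fraction of the vertices are good and have $F$-orbits of size at least $L_1$.
\end{quote}

Next, fix a level $m$, a nonempty set $S\subseteq X_m$ and a rational $\eta\in(0,1/2]$. Put $\alpha=\delta p^{-m}/2$. Let $J\subseteq X_n$ be the set of descendants of $S$. When $S$ is $F$-invariant, we have the frame consisting of the root, $J$ and $I=X_n$. For this frame $\Phi=F$, $L=1$ and $U=V_n(H)|_J$. The proof of Proposition \ref{next} uses the bound $m_0$ only to know that $n-j\ge m_0$, so the proposition applies to this frame for large $n$. Its error probabilities are summable in $n$. There are countably many triples $(m,S,\eta)$, so by the Borel--Cantelli lemma, almost surely:

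\begin{quote}
(II)\quad For every triple $(m,S,\eta)$ and all large $n$, if $S$ is $F$-invariant and the frame satisfies hypotheses (a)--(c) of Proposition \ref{next}, then it satisfies the conclusion.
\end{quote}

Fix an outcome for which (I) and (II) hold, and fix $\eta$. Choose $m$ so that the set $S$ of good vertices in $X_m$ has at least $(1-\eta)p^m$ elements. Then $S$ is $F$-invariant and $|J|\ge(1-\eta)p^n\ge p^n/2$. Let $j$ and $\theta$ be the constants of Proposition \ref{next} for $\alpha$ and $\eta$. We check its hypotheses for large $n$ and dense $\ell\in[n-j,n)$.

Hypothesis (b) holds because the vertices of $S$ are good.

For (c), let $Z\subseteq J_\ell$ be $F$-invariant with $|Z|\ge\theta|J|$. For some $c\in S$, the $F_c$-invariant set $Z'=Z\cap X_\ell(c)$ has at least $p^{-m}|Z|$ elements. For large $n$ this gives $p^\ell\le p^{\beta(\ell-m)}|Z'|$. Property $(\mathrm B_{\ell-m})$ of $c$, with $I=X_\ell$, then yields
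\[
\dim B(J_\ell)|_Z\ge\dim V_\ell(H)|_{Z'}\ge\delta|Z'|/2\ge\alpha|Z|.
\]

For (a), condition (T1) holds by aperiodicity. To check (T2), use (I) to find a level $m'$ on which all but a $\theta/16$ fraction of the vertices are good and have orbits of size at least $L_0(\theta/8)$. An admissible $R$ is normal in $F$, fixes $X_n$ pointwise, and has $\log_p|F:R|\le2p^n$. Apply Lemma \ref{small} below each of these good vertices, and the bound $r\le2$ elsewhere. We get
\[
\sum_{x\in X_\ell}r(x,R)\le\frac\theta8p^\ell+\frac\theta8p^\ell+4p^{m'}p^{n}p^{-2\beta(\ell-m')},
\]
which is at most $\theta p^n/2\le\theta|J|$ for large $n$.

By (II), for all large $n$,
\[
\dim V_n(H)\ge\dim V_n(H)|_J\ge\dim V_n|_J-\eta p^n\ge\dim V_n-2\eta p^n .
\]
As $\eta$ was arbitrary, $\dim V_n-\dim V_n(H)=o(p^n)$. The theorem now follows from \eqref{order}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two} and Corollaries \ref{fg} and \ref{threehalves}]
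If $\dimh G=0$, there is nothing to prove. Otherwise, let $a\in G$ be aperiodic and let $b,h\in G$ be random. By Theorem \ref{aperiodic}, $b$ is almost surely aperiodic. So by Theorem \ref{main}, the group $H=\langle a,b^h\rangle$ almost surely satisfies $\log|G_n:H_n|=o(p^n)$. The element $b^h$ is itself Haar distributed, and this proves Corollary \ref{threehalves}. Taking $a$ random as well, and using Theorem \ref{aperiodic} once more, proves Theorem \ref{two}. Corollary \ref{fg} follows.
\end{proof}

\section{The hypotheses}\label{limits}

Some condition on $a$ and $b$ is needed in Theorem \ref{main}. For $p=2$, any two involutions generate a dihedral group, and solvable subgroups of $\Gamma$ have dimension zero \cite{av}. The following example shows that transitivity is needed too, even for Corollary \ref{fg}.

\begin{example}\label{ex}
Let $\mathcal N$ be a union of intervals $[r_k,s_k)$ of positive integers, with $r_{k+1}=s_k+k$. Let $G$ consist of the elements that fix $X_1$ and satisfy the following conditions for $\ell\ge1$.
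\begin{itemize}
\item If $\ell\in\mathcal N$, the labels are constant on $X_\ell(0)$.
\item If $\ell\notin\mathcal N$, the labels are constant on $X_\ell(c)$ for each $c\in X_1\setminus\{0\}$.
\end{itemize}
This is a closed group with $p$ orbits on the boundary. Since $\dim V_\ell(G)\ge p^{\ell-1}$ for all $\ell\ge1$, we have $\dimh G\ge1/p$.

Let $H\subseteq G$ be generated by at most $k$ elements, and put $n=s_k+k$. The constant labels on the levels in $[r_k,s_k)$ define a homomorphism from $H$ to an elementary abelian group. So $H$ induces a group of order at most $|\Gamma_{r_k}|\,p^k$ on $X_{s_k}(0)$. By $k$ applications of Schreier's formula, the group induced on $X_n(0)$ has order at most $p^{C}$, where $C$ depends only on $p$, $r_k$ and $k$. The group induced on the rest of $X_n$ has order at most $p^{p^{s_k}+pk}$.

Choose each $s_k$ so large that $p^{s_k}\ge C+pk$. Then $\gamma_n(H)\le2p^{1-k}$. Hence every finitely generated subgroup of $G$ has dimension zero.
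\end{example}

Our proof uses the fact that $\Gamma$ is a pro-$p$ group, both for the filtration by degree and in Lemma \ref{rank}. It does not settle the following question.

\begin{question}
Does Theorem \ref{two} hold for every closed, spherically transitive subgroup of the full automorphism group of a regular rooted tree?
\end{question}

\end{document}
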